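\documentclass[a4paper]{amsart}

\usepackage{amsmath, amsfonts, amsthm, amssymb, fullpage, enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CS}{\mathfrak{C}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title{Quasi-isometries between the Higman--Thompson groups, the groups $V_n(G)$ and the Neretin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Higman--Thompson groups $V_n$ and $V_m$ are quasi-isometric whenever $n-1$ and $m-1$ have the same prime divisors. The group $V_n$ is also quasi-isometric to all of its supergroups $V_n(G)$, where $G\leq S_n$, and to the Neretin group of the $(n+1)$-regular tree, a simple locally compact group with no lattices. Our quasi-isometries are induced, in a coarse sense, by homeomorphisms of Cantor space. Among quasi-isometries of this kind the classification is complete: the condition on prime divisors is also necessary. The main tool is a method of recoding infinite trees, in which information carried by a vertex is hidden in a non-amenable family of rearrangements below it.
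\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large scale geometry of the Higman--Thompson groups $V_n$ and some of their supergroups, which we define as follows.

Let $\T_n$ be the rooted tree of finite words over $\{1,\ldots,n\}$, let $\CS_n$ be its boundary, and let $\CS_{n,r}$ be the disjoint union of $r$ copies of $\CS_n$. Each vertex $\alpha$ in one of the $r$ copies of $\T_n$ determines a \emph{cone} $[\alpha]=\{\alpha\xi:\xi\in\CS_n\}$. A group $G\leq\Aut(\T_n)$ is \emph{self-similar} if, for each $g\in G$ and each letter $i$, there is $g'\in G$ with $(i\xi)\cdot g=(i\cdot g)(\xi\cdot g')$ for all $\xi$. For such $G$, the group $V_{n,r}(G)$ consists of the homeomorphisms of $\CS_{n,r}$ of the form
\[
\alpha_j\xi\mapsto\beta_j(\xi\cdot g_j),
\]
where $[\alpha_1],\ldots,[\alpha_k]$ and $[\beta_1],\ldots,[\beta_k]$ are partitions into cones and $g_j\in G$ (see \cite{Nekrashevych}). We omit $r$ when $r=1$, and $G$ when it is trivial. Three cases interest us.
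\begin{itemize}
\item Trivial $G$ gives the Higman--Thompson groups $V_{n,r}$ of \cite{Higman}, with $V_2$ being Thompson's group $V$.
\item A group $G\leq S_n$, acting on every letter simultaneously, gives the group $V_n(G)$ of Farley and Hughes \cite{FarleyHughes}.
\item The group $G=\Aut(\T_n)$ gives the \emph{Neretin group} $N_{n,r}$. It is locally compact and compactly generated, with $G\wr S_r$ as a compact open subgroup. The group $N_{n,2}$ is the group of almost automorphisms of the $(n+1)$-regular tree introduced in \cite{Neretin}.
\end{itemize}

Algebraically these groups are far from interchangeable. By work of Higman and Pardo \cite{Higman,Pardo}, $V_{n,r}\cong V_{m,s}$ if and only if $n=m$ and $\gcd(r,n-1)=\gcd(s,n-1)$. Bleak, Donoven and Jonu\v{s}as \cite{BDJ} showed that $V_n(G)\cong V_n$ precisely when $G\leq S_n$ is semiregular, the necessity being due to Farley and Hughes. Their isomorphism is conjugation by a transducer which recodes the tree so as to absorb the action of $G$. The Neretin groups have no lattices at all, by a theorem of Bader, Caprace, Gelander and Mozes \cite{BCGM}.

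We ask which of these distinctions survive when isomorphism is weakened to quasi-isometry, and find that many do not. For example, $V_3$ is quasi-isometric to $V_5$, and $V$ is quasi-isometric to the Neretin group of the trivalent tree.

Earlier comparisons between these groups have mostly concerned embeddings \cite{ArocaBleak,BDPR}. Finiteness properties separate some groups $V_n(G)$ with $G$ infinite up to quasi-isometry \cite{SWZ}. Le Boudec \cite{LeBoudec} proved that the Neretin groups are compactly presented, with Dehn function bounded by that of $V_{n,r}$. To our knowledge, no two non-isomorphic groups $V_{n,r}$ were known to be quasi-isometric, and it was not known whether a Neretin group is quasi-isometric to any finitely generated group.

Two earlier ideas lie behind our proofs. One is the absorption of labels by recoding in \cite{BDJ}. The other is Whyte's use of Hall's marriage theorem to produce bijections of bounded displacement in non-amenable spaces \cite{Whyte}, which we apply at infinitely many places in a tree at once. A condition on prime divisors also appears in the classification by Genevois and Tessera \cite{GenevoisTessera} of lamplighters over non-amenable groups.

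\subsection{Some further notation}

Functions are composed from left to right, and word metrics are right-invariant. From now on, each self-similar group is assumed to be \emph{either finite or the full automorphism group of its tree}.

Fix a Cantor space $\CS$, ordered lexicographically, so that each non-empty clopen set has a least point. A \emph{signature} $\Sigma$ consists of a finite set of \emph{sorts} and a finite set of \emph{symbols}. Each symbol has an output sort and $k\geq2$ ordered \emph{places}, each with a sort; we call $k$ its \emph{arity}. We write $\Sigma_n^e$ for the signature with one sort and $e$ symbols, all of arity $n$, and put $\Sigma_n=\Sigma_n^1$.

A \emph{$\Sigma$-tree} is an infinite rooted tree, together with a homeomorphism from its boundary onto a clopen subset of $\CS$, called its \emph{support}. Each vertex carries a symbol and has one child in each place of that symbol. The \emph{sort} of a vertex is the output sort of its symbol, and must equal the sort of the place it occupies. We identify a vertex with the subtree hanging from it, so every vertex has a support. We write $\min t$ for the least point of the support of $t$. A $\Sigma_n$-tree is \emph{increasing} if the children of every vertex appear in increasing order of $\min$. Increasing trees are a model for unordered $n$-ary trees.

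A \emph{forest} $f$ is a finite set of trees whose supports partition $\CS$, and $|f|$ is the number of these trees. Let $P_d(f)$ be the partition of $\CS$ by the supports of the vertices at depth $d$. A \emph{cut} of $f$ is a forest consisting of subtrees of $f$. Every member of a cut of size $k$ lies at depth less than $k$. Define
\[
\delta(f,f')=\text{the least size of a common cut of $f$ and $f'$},
\]
which may be infinite. Then $\delta(f,f)=|f|$. Taking common refinements shows that $\delta$ satisfies the triangle inequality. A \emph{space} in a given class of forests is an equivalence class for the relation $\delta<\infty$. The \emph{trees of} a space are the subtrees of its forests.

A map $\Phi:Y\to Y'$ between spaces is \emph{controlled} if it satisfies the following conditions.
\begin{enumerate}
\item[(E1)] There is $C$ with $\delta(f\Phi,f'\Phi)\leq C\delta(f,f')$ for all $f,f'\in Y$.
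\item[(E2)] For each $d$ there is $d'$ such that, for all $f\in Y$, the partition $P_{d'}(f)$ refines $P_d(f\Phi)$, and $P_{d'}(f\Phi)$ refines $P_d(f)$.
\end{enumerate}
The spaces are \emph{equivalent} if there are controlled maps $\Phi:Y\to Y'$ and $\Psi:Y'\to Y$, and a constant $C$, with $\delta(f,f\Phi\Psi)\leq C|f|$ and $\delta(f',f'\Psi\Phi)\leq C|f'|$ for all $f\in Y$ and $f'\in Y'$. This is an equivalence relation. We write $\Sigma\sim\Sigma'$ if every space of $\Sigma$-forests (a \emph{$\Sigma$-space}) is equivalent to some $\Sigma'$-space, and conversely.

We check (E2) by the following \emph{bounded gaps criterion}. Suppose that, in both $f$ and $f\Phi$, every descending path of $B$ vertices contains one whose support occurs in both forests. A common support at depth $d$ in one forest is properly contained in at most $d$ others, so it has depth less than $(d+1)B$ in the other forest. Hence (E2) holds with $d'=(d+B)B$.

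\subsection{Statement of Results}

Our first theorem is the coarse counterpart of the isomorphism theorem of \cite{BDJ}. Semiregularity plays no role in it, and even $n$ is allowed to change.

\begin{thm}\label{thm:first}
Let $n,m\geq2$, and suppose that $n-1$ and $m-1$ have the same prime divisors. Then $V_n(G)$ and $V_m(H)$ are quasi-isometric for all $G\leq S_n$ and $H\leq S_m$. Both are quasi-isometric to $V_n$ and to the Neretin groups $N_{n,r}$.
\end{thm}

By Rubin's Theorem \cite{Rubin}, an isomorphism $\Phi$ between two of our groups is conjugation by a homeomorphism $\psi$ of Cantor spaces. That is, $x\psi(x\Phi)^{-1}=\psi$ for all $x$. We call a quasi-isometry $\Phi:V_{n,r}(G)\to V_{m,s}(H)$ \emph{spatial} if there is a homeomorphism $\psi:\CS_{n,r}\to\CS_{m,s}$ such that the homeomorphisms
\[
x\psi(x\Phi)^{-1},\qquad x\in V_{n,r}(G),
\]
form an equicontinuous family, as do their inverses. Theorem \ref{thm:first} is contained in the following classification.

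\begin{thm}\label{thm:full}
Let $n,m\geq2$ and $r,s\geq1$. Let each of $G\leq\Aut(\T_n)$ and $H\leq\Aut(\T_m)$ be a finite self-similar group or the full automorphism group. There is a spatial quasi-isometry $V_{n,r}(G)\to V_{m,s}(H)$ if and only if $n-1$ and $m-1$ have the same prime divisors.
\end{thm}

We do not know whether every quasi-isometry between these groups is spatial. In particular, we do not decide whether $V_2$ and $V_3$ are quasi-isometric.

\section{Spatial Quasi-isometries}

In this section we relate the groups to spaces of forests, and show that the condition in Theorem \ref{thm:full} is necessary.

\subsection{Groups as spaces of forests}

\begin{lem}\label{lem:model}
Let $\Gamma=V_{n,r}(G)$ and $\CS=\CS_{n,r}$. There are a space $Y(\Gamma)$ and a map $x\mapsto f_x$ from $\Gamma$ onto $\{f\in Y(\Gamma):|f|=r\}$ with the following properties.
\begin{enumerate}[(a)]
\item If $G$ is finite, $Y(\Gamma)$ is a $\Sigma_n^e$-space with $e=|G|^{n-1}$. If $G=\Aut(\T_n)$, it is a space of increasing $\Sigma_n$-forests.
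\item $P_d(f_x)$ consists of the sets $[\alpha]x$ with $\alpha$ of depth $d$.
\item The quantity $\delta(f_x,f_y)$ is bounded on a set of pairs $(x,y)$ if and only if the word metric is.
\end{enumerate}
Moreover, every $\Sigma_n$-space is carried to some $Y(V_{n,s})$ by a homeomorphism of Cantor spaces.
\end{lem}

\begin{proof}
Consider the injections $a:\CS_n\to\CS$ which have the form $\alpha_j\xi\mapsto\beta_j(\xi\cdot g_j)$ on the cones of a partition of $\CS_n$, and their classes $Ga$. The support of $Ga$ is the image of $a$. Its children are the classes of the maps $\xi\mapsto(i\xi)\cdot a$; this set of $n$ classes is well defined by self-similarity. Call the classes of the maps $\xi\mapsto\beta\xi$ \emph{standard}. All but finitely many descendants of a class are standard.

Suppose $G$ is finite. Any $n$ classes with disjoint supports are the children of exactly $n!\,|G|^n/|G|=n!\,e$ classes. For each such set of children, match these parents with the pairs consisting of an ordering of the children and a symbol of $\Sigma_n^e$. If $G=\Aut(\T_n)$ there is exactly one parent, and we order its children increasingly.

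In either case each class now determines a tree. Distinct classes give distinct trees, since a standard class is determined by its support, and a class is recovered from its standard descendants by working upwards. In the same way, every tree (increasing, in the second case) whose sufficiently deep subtrees come from standard classes itself comes from a class. So the forests made from classes form a space $Y(\Gamma)$.

Let $f_x$ consist of the classes of the restrictions of $x$ to the $r$ copies of $\CS_n$. This gives the required surjection, along with (a) and (b). The action of $\Gamma$ on classes by right multiplication preserves $\delta$, so $\delta(f_x,f_y)=\delta(f_{xy^{-1}},f_1)$. The stabiliser of $f_1$ is the compact open subgroup $G\wr S_r$. Only finitely many forests $f$ have $\delta(f,f_1)$ below a given bound. So $\delta(f_x,f_1)$ is bounded exactly on the relatively compact subsets of $\Gamma$, which is (c).

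Finally, a $\Sigma_n$-forest with $s$ trees defines a homeomorphism $\CS_{n,s}\to\CS$, which carries $Y(V_{n,s})$, with its natural orderings, to the space containing that forest.
\end{proof}

\begin{lem}\label{lem:spatial}
Let $\Gamma=V_{n,r}(G)$ and $\Gamma'=V_{m,s}(H)$. If $Y(\Gamma)$ and $Y(\Gamma')$ become equivalent when their Cantor spaces are identified by a homeomorphism $\psi$, then there is a spatial quasi-isometry $\Gamma\to\Gamma'$.
\end{lem}

\begin{proof}
By (E1), the images of the forests $f_x$ have bounded size. Their sizes are congruent to $s$ modulo $m-1$. So boundedly many operations, each splitting a tree into its children or merging $m$ trees, turn the image of $f_x$ into some $f_{x'}$ with $x'\in\Gamma'$. The same applies in the other direction. By Lemma \ref{lem:model}(c), the map $x\mapsto x'$ is a coarse equivalence. A coarse equivalence between word metrics is a quasi-isometry \cite{CH}. By Lemma \ref{lem:model}(b), condition (E2) says that the maps $x\psi x'^{-1}$ and their inverses are equicontinuous.
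\end{proof}

Bounded subsets of our groups are equicontinuous. It follows that compositions and quasi-inverses of spatial quasi-isometries are spatial.

\subsection{Prime divisors}

\begin{prop}\label{prop:necessary}
If there is a spatial quasi-isometry $\Phi:V_{n,r}(G)\to V_{m,s}(H)$, then every prime dividing $m-1$ divides $n-1$.
\end{prop}

\begin{proof}
Suppose the prime $p$ divides $m-1$ but not $n-1$. For a clopen set $U\subseteq\CS_{m,s}$, let $\mu(U)\in\Z/p$ be the number of cones in a partition of $U$. This is well defined, additive, and invariant under $V_{m,s}(H)$. Let $\psi$ be the homeomorphism associated to $\Phi$, and put $\nu(U)=\mu(U\psi)$ for clopen $U\subseteq\CS_{n,r}$.

By equicontinuity there is $d$ such that every map $x\psi(x\Phi)^{-1}$ sends each cone of depth $d$ into a cone of depth one. So if $\beta$ has depth one, the set
\[
W_\beta=[\beta](x\Phi)\psi^{-1}
\]
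is a union of sets $[\alpha]x$ with $\alpha$ of depth $d$. Also $\nu(W_\beta)=\mu([\beta])=1$.

Choose $k>0$ with $k\equiv1\pmod{n-1}$ and $k\equiv0\pmod p$. By the pigeonhole principle, there are $k(rn^d-1)$ disjoint cones on which $\nu$ takes a single value and which do not cover $\CS_{n,r}$. Group them into $rn^d-1$ sets of $k$ cones; then $\nu$ vanishes on each set. Each of these sets, and also the complement of their union, consists of a number of cones congruent to $1$ modulo $n-1$. Hence some $x\in V_{n,r}$ maps the cones of depth $d$ onto these $rn^d$ sets. For this $x$, at most one of the disjoint sets $W_\beta$ has non-zero $\nu$-value. There are $sm\geq2$ of them, a contradiction.
\end{proof}

\section{Equivalences as recodings of trees}

In this section we develop two ways of changing a signature without changing its spaces up to equivalence: adding redundant symbols, and grouping symbols into blocks.

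\subsection{Regions}

Suppose some non-root vertices of each forest in a class have been declared \emph{red}. We assume that the redness of a vertex of depth at least two is determined by the subtree at its grandparent and its position in that subtree. The \emph{region} of a red vertex is obtained by truncating the subtree there at the first red vertices strictly below it. These are retained as leaves, which remember only their supports and sorts. The roots of the forest have \emph{top regions}, defined in the same way. Cuts of regions are defined as for trees, and may contain leaves.

\begin{lem}\label{lem:regions}
Let $\Y$ and $\Y'$ be the classes of forests obtained from the same top regions by repeatedly attaching, in all possible ways, regions from sets $\Rg$ and $\Rg'$ respectively. Suppose $\theta:\Rg\to\Rg'$ is a bijection which preserves the sort of the root, and that $R$ and $R\theta$ always have a common cut of size at most $B$. Then each space in either class is equivalent to a space in the other.
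\end{lem}

\begin{proof}
The regions $R$ and $R\theta$ have the same support and the same leaves. So we may define $f\Phi$ by simultaneously replacing the region $R$ of every red vertex of $f$ by $R\theta$. Common supports occur with bounded gaps. This shows both that $f\Phi$ is a forest and that (E2) holds. Using $\theta^{-1}$ gives an inverse to $\Phi:\Y\to\Y'$. By symmetry it is enough to prove (E1) for $\Phi$; it then follows that $\Phi$ maps spaces onto spaces.

For a vertex $t$ of $f$, let $t^*$ be the result of making the replacement at every red vertex of $t$, including $t$ itself if it is red. Suppose $t$ is red, or lies at depth at least $B$ in the region or top region containing it. Then $t^*$ is a subtree of $f\Phi$.

Take a common cut of $f$ and $f'$ and refine it by descending two levels. At and below the new cut, $f$ and $f'$ have the same red vertices. Now descend $B$ further levels, stopping early on any path which meets a red vertex. As $t$ ranges over the resulting cut, the trees $t^*$ form a common cut of $f\Phi$ and $f'\Phi$. If $k$ bounds the arities, we obtain $\delta(f\Phi,f'\Phi)\leq k^{B+2}\delta(f,f')$.
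\end{proof}

Our first application passes from $V_{n,r}$ to $N_{n,r}$. The ordering of the children of a vertex will be hidden in the shape of the tree a little further down.

\begin{prop}\label{prop:neretin}
Every space of increasing $\Sigma_n$-forests is equivalent to a $\Sigma_n$-space.
\end{prop}

\begin{proof}
Address the vertices of an increasing tree by words in $\{1,\ldots,n\}$, and call a vertex red if its address ends in $nn$. A $\Sigma_n$-forest is the same as an increasing forest with an element of $S_n$ at each vertex, recording the order of its children. Move this label from each vertex $v$ to $vnn$. This gives a bijection from the $\Sigma_n$-forests to the class $\Y$ of increasing forests with a label from $S_n$ at each red vertex. It does not change supports. A common cut in $\Y$ is a common cut of the corresponding $\Sigma_n$-forests, and the converse holds after descending two levels. So corresponding spaces are equivalent.

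Let $\Rg$ be the set of unlabelled regions. By Lemma \ref{lem:regions}, it remains to find a bijection $S_n\times\Rg\to\Rg$ of \emph{bounded displacement}, meaning that each region and its image have a common cut of bounded size.

For a vertex $v$ and $j\geq0$, call the list of subtrees $v1^j2,\ldots,v1^jn$ the $j$th \emph{item} of $v$. Let $R$ be a region, with items $I_0,I_1,\ldots$ at its root. The last member $a$ of $I_1$ has address $1n$, so it is not red. Let its items be $J_0,J_1,\ldots$. Delete $J_1$ from the sequence of items of $a$, write $I_1'$ for the resulting new version of $I_1$, and insert $J_1$ into the items of the root in one of two ways:
\[
R\iota_0:\quad I_0,\;J_1,\;I_1',\;I_2,\ldots\qquad\qquad
R\iota_1:\quad I_0,\;I_1',\;J_1,\;I_2,\ldots.
\]
We have $\min J_1>\min a\geq\min I_1>\min R$, and $\min a$ is unchanged. So both results are increasing. The items $I_0$ and $J_0$ remain in position $0$, and the red vertices of an item in position $j\geq1$ do not depend on $j$. So both results are regions. Each has a common cut with $R$ of size at most $4n$.

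The maps $\iota_0$ and $\iota_1$ are injective. Their images are disjoint, because $\min J_1>\min I_1'$. Composing them gives $n!$ injections with disjoint images, that is, an injection $S_n\times\Rg\to\Rg$ of bounded displacement. There is also the injection $R\mapsto(1,R)$. The Schr\"oder--Bernstein construction yields a bijection which agrees at each point with the first injection or with the inverse of the second. It therefore has bounded displacement.
\end{proof}

\subsection{Redundant symbols}

A \emph{term} over $\Sigma$ is a finite tree built from at least one symbol, with matching sorts, whose leaves are distinct variables. Its \emph{profile} consists of the multiset of sorts of its variables, which we call its \emph{inputs}, and its output sort. Its \emph{weight} is the number of variables minus one. Symbols are regarded as terms, and the weight of a term is the sum of the weights of its symbols. Two signatures with the same sorts \emph{simulate each other} if every symbol of either has the profile of a term over the other.

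For the next two lemmas, let $\Sigma$ be a signature with all arities at least three, and let $\Sigma_0$ be a subset of its symbols. Suppose the places of all symbols are coloured from a finite palette, with distinct places of any one symbol having distinct colours. For a set $I$ of colours, call a tree \emph{$I$-admissible} if every vertex occupying a place with colour in $I$ carries a symbol of $\Sigma_0$.

Fix $I$ and a colour $i\notin I$, and call a vertex red if it occupies a place of colour $i$. Let $\Rg$ be the set of regions at the roots of $I$-admissible trees. Every vertex has at least two children which are not red. Taking the first two of them repeatedly gives an infinite binary subtree of each region, whose vertices we address by $\{0,1\}^*$.

For incomparable addresses $\alpha$ and $\beta$, the \emph{swap} $(\alpha\;\beta)$ exchanges the subtrees at $\alpha$ and $\beta$ if these vertices carry the same symbol, and does nothing otherwise. The supports of their ancestors are adjusted accordingly. Each swap is an involution of $\Rg$. The next lemma says that the swaps act non-amenably.

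\begin{lem}\label{lem:swaps}
There are $d$ and $\varepsilon>0$ such that, for every finite $F\subseteq\Rg$, some swap $w=(\alpha\;\beta)$ with $|\alpha|,|\beta|\leq d$ satisfies $|Fw\setminus F|\geq\varepsilon|F|$.
\end{lem}

\begin{proof}
Otherwise there are non-empty finite sets $F_j$ with $|F_jw\setminus F_j|/|F_j|\to0$ for every swap $w$. A weak-$*$ limit point of their uniform measures is a Borel probability measure on the Stone--\v{C}ech compactification $\Omega$ of $\Rg$, invariant under all swaps.

For incomparable addresses in a region, write $\alpha\prec\beta$ if the subtree at $\alpha$ has the smaller value of $\min$. By continuous extension, each point of $\Omega$ determines a symbol at every address, and a relation $\prec$. This relation totally orders any set of pairwise incomparable addresses, and swaps transport the symbols and this order as they do in $\Rg$. Moreover,
\begin{equation}\label{eq:monotone}
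\beta\prec\alpha\quad\Longrightarrow\quad\beta\prec\alpha\gamma\ \text{ for all words }\gamma.
\end{equation}

For an address $\alpha$ and a symbol $\sigma$, let $E_{\alpha,\sigma}$ be the event that every extension of $\alpha$ has an extension carrying $\sigma$. These countably many Borel sets cover $\Omega$, since otherwise we could descend the tree so as to avoid each symbol in turn. Fix one, $E=E_{\alpha,\sigma}$, of positive measure, and condition on it. Exchanging two subtrees below $\alpha$ whose roots carry $\sigma$ preserves $E$.

For $\gamma$ extending $\alpha$, let $\gamma^+$ be the first extension of $\gamma$ in the shortlex order which carries $\sigma$, allowing $\gamma$ itself. Define random addresses
\[
u=(\alpha0)^+,\qquad v=(\alpha1)^+,\qquad u_0=(u0)^+,\qquad u_1=(u1)^+.
\]
Exchanging the subtrees at $u$ and $v$ does not change these two addresses. So it defines an involution of $E$. This involution agrees with a fixed swap on each set of a countable partition, and hence preserves the measure. Thus $v\prec u$ has probability $1/2$.

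Similarly, exchanging the subtrees at any two of $u_0,u_1,v$ changes none of the four addresses and preserves the measure. So $v$ is the first of these three with probability $1/3$. But by \eqref{eq:monotone}, $v$ is the first of them whenever $v\prec u$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:removal}
Suppose that for each $\sigma\in\Sigma$ and each colour $i$ there is a term $\tau_{\sigma,i}$ over $\Sigma_0$, with the same variables and output sort as $\sigma$, such that
\begin{enumerate}[(a)]
\item each variable occupies a place of the same sort and colour in $\tau_{\sigma,i}$ as in $\sigma$;
\item every place of colour $i$ in $\tau_{\sigma,i}$ is occupied by a variable.
\end{enumerate}
Then $\Sigma\sim\Sigma_0$.
\end{lem}

\begin{proof}
Fix $I$ and $i\notin I$ as above, and let $\Rg_0\subseteq\Rg$ consist of the regions whose root symbol lies in $\Sigma_0$. Define $\pi:\Rg\to\Rg_0$ by replacing the root symbol $\sigma$ by $\tau_{\sigma,i}$. By (a) and (b), this preserves $I$-admissibility and neither creates nor destroys a red vertex. The map $\pi$ has bounded displacement and is at most $|\Sigma|$-to-one.

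Take $d$ and $\varepsilon$ from Lemma \ref{lem:swaps}, and choose $j$ with $(1+\varepsilon)^j\geq|\Sigma|$. For finite $F\subseteq\Rg$, let $F'$ be the finite set of regions obtained from members of $F$ by at most $j$ swaps of depth at most $d$. Then $|F'|\geq|\Sigma||F|$, so $|F'\pi|\geq|F|$. By Hall's marriage theorem for families of finite sets, there is an injection $\Rg\to\Rg_0$ sending each $R$ into $\{R\}'\pi$. It preserves the sort of the root and has bounded displacement. Applying the Schr\"oder--Bernstein construction to this injection and the inclusion $\Rg_0\subseteq\Rg$ gives a bijection $\theta:\Rg\to\Rg_0$ with the same two properties.

Attaching regions from $\Rg$ produces the $I$-admissible forests. Attaching regions from $\Rg_0$ to the same top regions produces the $(I\cup\{i\})$-admissible forests. By Lemma \ref{lem:regions}, these two classes have the same spaces up to equivalence.

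Start with $I=\emptyset$ and add the colours one at a time. We arrive at the class of forests whose non-root vertices all carry symbols of $\Sigma_0$. Passing to the cut at depth one gives an equivalence from each space in this class to a $\Sigma_0$-space, with the inclusion as the reverse map. Every $\Sigma_0$-space arises in this way.
\end{proof}

\begin{prop}\label{prop:simulate}
If $\Sigma$ and $\Sigma'$ simulate each other and all their arities are at least three, then $\Sigma\sim\Sigma'$.
\end{prop}

\begin{proof}
First observe that adding finitely many duplicates of symbols does not change the $\sim$-class of such a signature. Indeed, colour the $j$th place of each symbol by $j$, and apply Lemma \ref{lem:removal} with $\tau_{\sigma,i}$ the original of which $\sigma$ is a copy.

Let $k$ bound the arities, and take a palette of $2k+1$ colours. Let $\widehat\Sigma$ contain one copy of each symbol of $\Sigma$ for each injective colouring of its places. Define $\widehat\Sigma'$ in the same way. By the observation, $\Sigma\sim\widehat\Sigma$ and $\Sigma'\sim\widehat\Sigma'$.

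Let $\sigma\in\widehat\Sigma\sqcup\widehat\Sigma'$, and let $i$ be a colour. Choose a term over $\Sigma$ with the profile of $\sigma$, and match its variables with those of $\sigma$. Give the place of each variable the colour it has in $\sigma$. There are fewer than $k$ other places. Give them distinct colours, different from $i$ and from those already used. The result is a term over $\widehat\Sigma$ satisfying (a) and (b). Lemma \ref{lem:removal} gives $\widehat\Sigma\sqcup\widehat\Sigma'\sim\widehat\Sigma$, and by symmetry $\widehat\Sigma\sqcup\widehat\Sigma'\sim\widehat\Sigma'$.
\end{proof}

\subsection{Blocks}

A finite set $\Pi$ of terms over $\Sigma$ can itself be regarded as a signature. A $\Pi$-forest then \emph{expands} to a $\Sigma$-forest.

\begin{lem}\label{lem:marking}
Let $Y$ be a $\Sigma$-space, some of whose trees are called \emph{marked}. Suppose that
\begin{enumerate}[(a)]
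\item for some $B$, every descending path of $B$ vertices contains a marked one;
\item the part of a marked tree above its maximal marked proper subtrees is a term of $\Pi$;
\item substituting disjointly supported marked trees of the right sorts into a term of $\Pi$ gives a marked tree, whose maximal marked proper subtrees are those substituted.
\end{enumerate}
Then $Y$ is equivalent to a $\Pi$-space.
\end{lem}

\begin{proof}
By (b), a marked tree can be read as a $\Pi$-tree whose vertices are its marked subtrees. For $f\in Y$, let $f\Phi$ be the set of maximal marked subtrees of $f$, read in this way. By (a), a common cut of $f$ and $f'$ refines, at the cost of a bounded factor, to one consisting of marked trees. So $\Phi$ satisfies (E1), and takes values in a single $\Pi$-space $Y'$.

Expansion defines a map $\Psi:Y'\to Y$ which does not increase $\delta$. Applying (c) upwards from a common cut with some $f\Phi$ shows that $\Psi\Phi$ is the identity on $Y'$. Also $f\Phi\Psi$ is a cut of $f$ of depth less than $B$. Both maps satisfy the bounded gaps criterion.
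\end{proof}

For $L\geq1$, an \emph{$L$-block} is a term of weight at least $L$ whose proper subterms all have weight less than $L$. The $L$-blocks over $\Sigma$ form a finite signature $\Sigma[L]$.

\begin{cor}\label{cor:blocks}
We have $\Sigma\sim\Sigma[L]$.
\end{cor}

\begin{proof}
Let $Y$ be a $\Sigma$-space. We seek a function $c$ from the trees of $Y$ to $\{0,\ldots,L-1\}$ obeying the following rule. If $t$ has root symbol $\sigma$ and children $t_1,\ldots,t_k$, let $w$ be the weight of $\sigma$ plus $\sum_jc(t_j)$. Then $c(t)=w$ if $w<L$, and $c(t)=0$ otherwise.

On the vertices of one forest of $Y$, the rule can be satisfied down to any finite depth, and hence everywhere by compactness. All sufficiently deep subtrees of any tree of $Y$ belong to that forest, so the rule extends $c$ uniquely to all trees of $Y$. Mark the trees with $c=0$. Along a descending path, $c$ strictly decreases until it reaches zero. The terms between marked vertices are exactly the $L$-blocks. So Lemma \ref{lem:marking} applies.

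To obtain the $\Sigma[L]$-space containing a given forest, begin with its expansion. Put $c=0$ at the roots of its blocks, and let $c$ be the weight of the corresponding subterm at the other vertices.
\end{proof}

\begin{cor}\label{cor:labels}
We have $\Sigma_n^e\sim\Sigma_n$ for all $n\geq2$ and $e\geq1$.
\end{cor}

\begin{proof}
The signatures $\Sigma_n^e[2]$ and $\Sigma_n[2]$ have one sort and the same set of arities, all at least three. Apply Proposition \ref{prop:simulate} and Corollary \ref{cor:blocks}.
\end{proof}

\section{Quasi-isometry}

It remains to change the arity $n$ and the number of roots $r$. For the arity, the idea is to compare two signatures which have the same profiles of large weight. The hypothesis on primes ensures that certain residues are units.

\begin{prop}\label{prop:primes}
Suppose that $q=n-1$ divides $Q=\ell-1$, and that $q$ and $Q$ have the same prime divisors. Then $\Sigma_n\sim\Sigma_\ell$.
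\end{prop}

\begin{proof}
If $q=1$ then $Q=1$, so assume $q\geq2$. As sorts we use
\[
U=\{c\in\Z/Q:c\equiv1\pmod q\}.
\]
Every prime divisor of $Q$ divides $q$, so every element of $U$ is a unit of $\Z/Q$. Call a profile \emph{additive} if its output is the sum of its inputs. The weight of an additive profile is a multiple of $q$.

Let $L$ be a large multiple of $q$, and consider two signatures.
\begin{itemize}
\item $\Lambda$ has one $n$-ary symbol for each list of inputs in $U^n$, with their sum as its output.
\item $\Delta$ has one symbol for each additive profile of positive weight less than $L$ in which the output is $1$ or all of the inputs are $1$.
\end{itemize}
We show that $\Sigma_n\sim\Lambda\sim\Delta\sim\Sigma_\ell$.

\medskip\noindent
\emph{From $\Sigma_n$ to $\Lambda$.}
Given a $\Sigma_n$-forest, give its roots sort $1$, and give the children of a vertex of sort $c$ the sorts $c-q,1,\ldots,1$. This makes it a $\Lambda$-forest. Any additive assignment of sorts on one forest extends uniquely, working upwards, to all trees of its $\Sigma_n$-space. So forgetting sorts maps each $\Lambda$-space bijectively onto a $\Sigma_n$-space, preserving $\delta$ and supports, and every $\Sigma_n$-space arises.

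\medskip\noindent
\emph{From $\Delta$ to $\Sigma_\ell$.}
Mark the $\Delta$-trees of sort $1$. All children of an unmarked tree are marked. So Lemma \ref{lem:marking} applies, where $\Pi$ consists of the terms obtained from a symbol with output $1$ by inserting a symbol into each place whose sort is not $1$. Every $\Pi$-space arises, by expansion, so $\Delta\sim\Pi$.

The signature $\Pi$ involves only the sort $1$, so by additivity its weights are multiples of $Q$. It contains a symbol of weight $Q$, since $L>Q$. Hence $\Pi$ and $\Sigma_\ell$ simulate each other, and $\Pi\sim\Sigma_\ell$ by Proposition \ref{prop:simulate}.

\medskip\noindent
\emph{From $\Lambda$ to $\Delta$.}
We claim that each additive profile of weight $w$, with $L\leq w<2L$, is the profile of an $L$-block over $\Lambda$ and of an $L$-block over $\Delta$.

For $\Lambda$, write $w-q=w_1+w_2$, where $w_1$ and $w_2$ are multiples of $q$ between $0$ and $L-q$. Take a finite $n$-ary tree whose root has two children of weights $w_1$ and $w_2$, its other children being leaves. Assign the given inputs to the leaves, and obtain the remaining sorts by addition.

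For $\Delta$, let $c$ be the output, and let $k=w+1\leq2L$ be the number of inputs. Choose an integer $t$ with $t\equiv c\pmod Q$ and $2\leq t\leq Q+1$. Then $t\equiv1\pmod q$, so $t\geq3$. Since $L$ is large, some sort $c'$ occurs at least $Q^2$ times among the inputs. Reserve $Q^2$ copies of $c'$, and divide the other inputs as evenly as possible into $t$ classes.

As $c'$ is a unit, we can add fewer than $Q$ reserved copies to each of the first $t-1$ classes so as to make its sum equal to $1$. Put the remaining copies in the last class. Its sum is then $c-(t-1)=1$. Each class has size within $Q^2+1$ of $k/t$, and $L/(Q+1)\leq k/t\leq2L/3$. So, for large $L$, each class has between $2$ and $L$ members, and is the multiset of inputs of a symbol of $\Delta$ with output $1$. Substitute these $t$ symbols into the symbol with $t$ inputs equal to $1$ and output $c$. The result is an $L$-block, which proves the claim.

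In an additive profile of weight at least $2L$, we may replace $L+1$ of the inputs by their sum, which lies in $U$. This lowers the weight by $L$. By induction and the claim, every additive profile of weight at least $L$ is the profile of a term over $\Lambda[L]$, and of a term over $\Delta[L]$. Thus these two signatures simulate each other. By Proposition \ref{prop:simulate} and Corollary \ref{cor:blocks},
\[
\Lambda\sim\Lambda[L]\sim\Delta[L]\sim\Delta.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:roots}
There is a spatial quasi-isometry $V_{n,r}\to V_n$.
\end{lem}

\begin{proof}
Fix $\xi\in\CS$. Let $X_r$ be the set of tuples $(t,u_1,\ldots,u_{r-1})$ of $\Sigma_n$-trees which form a forest, with $\xi$ in the support of $t$. Let $\eta\in\{1,\ldots,n\}^\omega$ be the address of $\xi$ in $t$. Continue the list $u_1,\ldots,u_{r-1}$ with the subtrees hanging off the ray $\eta$, in order, $n-1$ at each level.

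This identifies $X_r$ with the set of pairs consisting of an address $\eta$ and a list $u_1,u_2,\ldots$ of trees whose supports partition $\CS\setminus\{\xi\}$. The description does not involve $r$, so we obtain a bijection $X_r\to X_1$.

Two tuples have a common cut of bounded size exactly when the following holds for some bounded $j$ and $j'$. Deleting the first $j$ and $j'$ letters of their addresses, and the first $j(n-1)$ and $j'(n-1)$ trees of their lists, leaves the same data, and the two sets of deleted trees have a common cut of bounded size. (Given a common cut, take $j$ and $j'$ to be $r$ more than the depths of its member containing $\xi$.) This condition does not involve $r$ either. So the bijection preserves boundedness of $\delta$ in both directions.

The vertex at depth $j$ on the ray has as its support the complement of the supports of the first $r-1+j(n-1)$ trees of the list. It follows that (E2) holds. Now restrict to the tuples whose forests lie in $Y(V_{n,r})$, and apply Lemma \ref{lem:model} as in the proof of Lemma \ref{lem:spatial}.
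\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:first} and \ref{thm:full}]
Proposition \ref{prop:necessary}, applied to a spatial quasi-isometry and to its quasi-inverse, shows that the condition on primes is necessary.

Conversely, suppose $n-1$ and $m-1$ have the same prime divisors, and put $\ell=(n-1)(m-1)+1$. The space $Y(V_{n,r}(G))$ is equivalent to a $\Sigma_n$-space. This follows from Corollary \ref{cor:labels} when $G$ is finite, and from Proposition \ref{prop:neretin} when $G=\Aut(\T_n)$. By Proposition \ref{prop:primes} it is then equivalent to a $\Sigma_\ell$-space.

Lemmas \ref{lem:model} and \ref{lem:spatial} now give a spatial quasi-isometry from $V_{n,r}(G)$ to some $V_{\ell,r'}$, and hence, by Lemma \ref{lem:roots}, to $V_\ell$. The same holds for $V_{m,s}(H)$. This proves Theorem \ref{thm:full}, of which Theorem \ref{thm:first} is a special case.
\end{proof}

\section{Examples and Remarks}

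We describe what Theorem \ref{thm:full} gives for small $n$. The finitely generated groups here are non-amenable, so by Whyte's theorem \cite{Whyte} our quasi-isometries between them can be taken to be bi-Lipschitz bijections.

\medskip\noindent $n=2$:\medskip

Thompson's group $V$ is quasi-isometric to the Neretin group of the trivalent tree. In this case the recoding of Proposition \ref{prop:neretin} is entirely explicit. Each item is a single tree, and the images of $\iota_0$ and $\iota_1$ partition $\Rg$, according to which of the items in positions $1$ and $2$ has the smaller least point. So the Schr\"oder--Bernstein construction is not needed.

Dehn functions are quasi-isometry invariants, so Le Boudec's inequality \cite{LeBoudec} between the Dehn functions of $N_{n,r}$ and $V_{n,r}$ is an equivalence.

The group $V$ is also quasi-isometric to discrete groups which are far from simple. Let $A$ be a non-trivial finite group, let $D\subseteq\CS_2$ be the set of sequences ending in $1^\omega$, and let $W=(\bigoplus_DA)\rtimes V$. This group is finitely generated, as $V$ is transitive on $D$. Given a finitely supported function $D\to A$ and a tree $f_x$ with $x\in V$, label each vertex by the value of the function at the end of the leftmost ray of its second child. This produces all the one-tree forests of a $\Sigma_2^{|A|}$-space. The group $W$ acts transitively on these forests, preserving $\delta$, with finite stabilisers. So Corollary \ref{cor:labels} applies.

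\begin{rem}
Thompson's group $V$ is quasi-isometric to a finitely generated group with an infinite locally finite normal subgroup. In particular, $V$ is not quasi-isometrically rigid.
\end{rem}

\noindent $n=3$:\medskip

The groups $V_3(G)$ with $G\leq S_3$ fall into two isomorphism classes \cite{BDJ}, but only one quasi-isometry class. This class also contains $V_5,V_9,V_{17},\ldots$. In passing from $V_3$ to $V_5$, the sorts of Proposition \ref{prop:primes} are the residues $1$ and $3$ modulo $4$. The corresponding attempt to pass from $V_2$ to $V_3$ would use both residues modulo $2$. It fails because inputs equal to $0$ cannot be grouped into classes with sum $1$, and Proposition \ref{prop:necessary} exploits exactly this failure.

\medskip\noindent $n=4$:\medskip

The four isomorphism classes of groups $V_4(G)$ listed in \cite{BDJ} likewise merge into one quasi-isometry class, which contains $V_{10},V_{28},V_{82},\ldots$. The group $V_n$ is simple when $n$ is even \cite{Higman}, so we obtain the following.

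\begin{rem}
The finitely presented simple groups $V_{3^k+1}$, for $k\geq1$, are pairwise non-isomorphic and pairwise bi-Lipschitz equivalent.
\end{rem}

What remains open is a coarse version of Rubin's Theorem: is every quasi-isometry between these groups spatial? By Theorem \ref{thm:full}, a positive answer would make the set of prime divisors of $n-1$ a complete quasi-isometry invariant for all the groups $V_{n,r}(G)$ considered here.

\end{document}
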